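\documentclass[10pt,journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,enumerate,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}{Construction}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}

\title{Explicit Cooling Codes, Masking Codes and Universal Sets\\ from Rank-Preserving Lists over Every Finite Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Over every finite field, and in particular over $\F_2$, we construct in deterministic polynomial time a list of $n^{O(1)}$ matrices of size $k\times n$ such that every $k$-dimensional subspace of $\F^n$ is mapped bijectively by one of them. Such a list can replace the binary MDS codes that do not exist. The construction is a selection network that moves the rank of a subspace to its first coordinates.

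For all $n$ and $t$, we obtain cooling codes for $t$ hot wires, and codes that mask $t$ stuck cells, which carry $n-t-O(\log t+\log\log n)$ bits and have deterministic polynomial-time encoding and decoding. The overhead has the same order as in the nonconstructive bound of Kuznetsov and Tsybakov from 1974. We also obtain $(n,k)$-universal sets of size $2^kk^{O(1)}\log n$, which removes the factor $k^{O(\log k)}$ from the 1995 construction of Naor, Schulman and Srinivasan.
\end{abstract}

\section{Introduction}

The wires of an on-chip bus heat up when they switch. Chee et al.~\cite{CEKV,CEKVW} proposed to control this by coding. The transmitted word records which wires switch, and it is subject to one or both of the following constraints:
\begin{enumerate}
\item[(A)] it is zero on a set of $t$ hot wires, known to the encoder but not to the decoder;
\item[(B)] its weight is at most $w$.
\end{enumerate}
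Constraint (A) is a special case of writing to a memory with $t$ stuck cells, a problem posed by Kuznetsov and Tsybakov~\cite{KT}.

\begin{definition}
Let $\cC_1,\ldots,\cC_M$ be pairwise disjoint subsets of $\F_2^n$, called \emph{codesets}. They form an \emph{$(n,t)$-masking code} of size $M$ if for every $t$-set $S$ of coordinates and every $z\in\F_2^S$, each codeset has a word $x$ with $x|_S=z$. They form an \emph{$(n,t)$-cooling code} if this holds for $z=0$. A cooling code whose words have weight at most $w$ is an \emph{$(n,t,w)$-low-power cooling (LPC) code}. The \emph{overhead} of a code is $n-t-\log M$.
\end{definition}

Over a field with at least $n$ elements, the cosets of an MDS code mask $t$ cells with no overhead. Binary MDS codes exist only for trivial parameters. The usual substitute is a list of linear codes: the encoder selects one in which $S$ is an information set, and tells the decoder which one it selected. The overhead is then governed by the logarithm of the size of the list. A random list of polynomial size works, and the difficulty is to write one down. We consider a stronger requirement, which covers all subspaces.

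\begin{definition}
A list of $k\times n$ matrices over $\F_q$ is an \emph{$(n,k)_q$-rank-preserving list} if for every $k$-dimensional subspace $W\subseteq\F_q^n$, some matrix $H$ of the list satisfies $HW=\F_q^k$.
\end{definition}

These lists are the hitting-set form of \emph{lossless rank extractors}. To our knowledge, explicit lists of polynomial size for general $k$ were known only over fields that grow with $k$ or $n$. We obtain the following results.

\begin{enumerate}[(I)]
\item An explicit $(n,k)_q$-rank-preserving list of size at most $n^C$, for all $n$, $k$ and $q$, where $C$ is an absolute constant (Theorem~\ref{thm:main}).
\item Explicit $(n,t)$-masking codes, and hence cooling codes, with overhead $O(\log(t+1)+\log\log n)$ for all $t$ (Theorem~\ref{thm:mask}). Explicit $(n,t,w)$-LPC codes with overhead $O(\log n)$ for all $t$ and all $w\ge\lfloor(n-t)/2\rfloor$ (Theorem~\ref{thm:lpc}).
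\item Masking codes that also correct errors (Section~\ref{sec:ecc}).
\item Explicit $(n,k)$-universal sets of size $2^kk^{O(1)}\log n$, which is optimal up to a polynomial in $k$ (Theorem~\ref{thm:univ}).
\end{enumerate}

The codes have no failure probability, and they use no random bits and no precomputed table. Our constants are very large, so the results are asymptotic. We do not treat weights below $\lfloor(n-t)/2\rfloor$.

The paper proceeds as follows. Section~\ref{sec:known} reviews earlier work and states the two published results on which the main construction and the codes rest. Section~\ref{sec:const} builds lists of constant size that preserve rank approximately, and Section~\ref{sec:main} assembles them into an exact list. Section~\ref{sec:enc} gives the encoding and decoding schemes, Section~\ref{sec:ecc} adds error correction, and Section~\ref{sec:univ} treats universal sets.

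\section{Upper Bounds and Known Results}
\label{sec:known}

Logarithms are binary, $[n]=\{1,\ldots,n\}$, and $n\ge4$. We write $\F$ for $\F_q$, and $V^\perp$ for the dual of $V$ under the standard bilinear form. Lists may have repeated members, and a \emph{mean} over a list refers to a uniformly chosen member. A procedure is \emph{efficient} if it is deterministic and runs in time polynomial in the length and in $\log q$. A code is efficient if its encoder and decoder are efficient when given only the parameters and their inputs. No constant depends on $q$.

\subsection{Upper Bounds}

Only $2^{n-t}$ words vanish on a given $t$-set, and each codeset contains one of them. Hence the overhead of every cooling, masking or LPC code is nonnegative. Kuznetsov and Tsybakov~\cite{KT} showed by a probabilistic argument that masking codes exist with overhead at most
\begin{equation}\label{eq:KT}
\log\ln\Bigl(2^t\tbinom nt\Bigr)+O(1)=\Theta(\log(t+1)+\log\log n),\qquad 1\le t<n .
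\end{equation}

\subsection{Some Known Constructions}

Partial spreads give efficient cooling codes with overhead at most one when $t+1\le n/2$, and efficient LPC codes of asymptotically optimal rate when $t\le0.687n$ and $w\ge(n-t)/2$~\cite{CEKV,CEKVW}. For masking codes with $t$ linear in $n$, Gabizon and Shaltiel~\cite{GS} obtained polylogarithmic overhead with a randomized encoder. Con, Gabrys and Yaakobi~\cite{CGY} obtained overhead $\varepsilon n$ with a deterministic encoder that runs in time $n^{O(1/\varepsilon)}$; their decoder need not know $t$.

Rank-preserving lists of polynomial size over fields of size polynomial in $n$ are due to Gabizon and Raz~\cite{GR} and to Forbes and Shpilka~\cite{FS}; see also~\cite{FG}. Guo, Raj, Shangguan and Zhang~\cite{GRSZ} reached non-prime fields of size polynomial in $k$, with weaker bounds over the remaining fields. Over $\F_2$, linear extractors and condensers yield ensembles of quasi-polynomial size~\cite{Che}.

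\subsection{Dimension Expanders and Small Sample Spaces}

\begin{proposition}[Bourgain and Yehudayoff~\cite{BY}, with the reduction of~\cite{DS}]\label{prop:BY}
There are constants $D$ and $\alpha\in(0,1)$ with the following property. For every $m$ one can efficiently construct $m\times m$ zero-one matrices $A_1,\ldots,A_D$ such that, over any field, every subspace $U$ of dimension at most $m/2$ satisfies
$\dim(U+\sum_iA_iU)\ge(1+\alpha)\dim U$.
\end{proposition}

For bounded $m$ one simply takes all matrices with a single one. We enlarge $D$ so that the list is closed under transposition. The number $\dim(U+AU)-\dim U$ is the rank of the form $(z,u)\mapsto z^TAu$ on $U^\perp\times U$, so it equals $\dim(U^\perp+A^TU^\perp)-\dim U^\perp$. Applying Proposition~\ref{prop:BY} to $U$ or to $U^\perp$, we get for \emph{every} subspace $U\subseteq\F^m$
\begin{equation}\label{eq:exp}
\sum_{i=1}^D\dim(U+A_iU)\ge D\dim U+\alpha\min\{\dim U,\ m-\dim U\}.
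\end{equation}

\begin{proposition}[Naor and Naor~\cite{NN}]\label{prop:NN}
Let $0<\varepsilon\le1/2$. The following lists can be constructed in deterministic time polynomial in $k$, $n$, $m$ and $1/\varepsilon$.
\begin{enumerate}[(i)]
\item A list of $k\varepsilon^{-O(1)}$ vectors in $\F_2^k$ on which every nonzero linear form equals one with frequency within $\varepsilon$ of $1/2$.
\item For $m$ a power of two, a list of $(m/\varepsilon)^{O(1)}\log n$ functions $g:[n]\to\{0,\ldots,m-1\}$ such that, for all $i\ne j$, the pair $(g(i),g(j))$ is within statistical distance $\varepsilon$ of uniform.
\end{enumerate}
\end{proposition}

\section{Approximate Lists of Constant Size}
\label{sec:const}

The \emph{rate} of a subspace $V\subseteq\F^m$ is $\dim V/m$. We begin with maps that halve the length and slightly raise the rate. Maps of this form are used as somewhere condensers by Li and Zhong~\cite{LZ}. We need the gain on average and at all rates, so we include a proof.

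\begin{lemma}\label{lem:half}
There are constants $L_0$ and $\gamma\in(0,1)$ such that for every $m$ one can efficiently construct a list of $L_0$ linear maps $\F^{2m}\to\F^m$ with the following property. If $V\subseteq\F^{2m}$ has rate $\rho$, then the mean rate of its image is at least
$$f(\rho)\triangleq\rho+\gamma\min\{\rho,1-\rho\}.$$
\end{lemma}
\begin{proof}
For $x,y\in\F^m$ let $P_1(x,y)=x$, $P_2(x,y)=y$, $P_3(x,y)=x+y$ and $Q_i(x,y)=x+A_iy$. The list has $D+1$ copies of each $P_j$ and one copy of each $Q_i$, so $L_0=4D+3$. Put
$$v=\tfrac12\dim V,\qquad \Delta=\sum_{j=1}^3\dim P_jV-3v,\qquad \mu=\min\{v,m-v\}.$$
Let $X=\{x:(x,0)\in V\}$, $Y=\{y:(0,y)\in V\}$ and $U=X\cap Y$. Then $\dim X=2v-\dim P_2V$, $\dim Y=2v-\dim P_1V$ and $X+Y\subseteq P_3V$. Therefore $\dim U\ge v-\Delta$. Since $U\times U\subseteq V$, we also have $\dim U\le v$, and so $\Delta\ge0$.

Now $Q_iV\supseteq U+A_iU$, and (\ref{eq:exp}) gives $\sum_i\dim Q_iV\ge D(v-\Delta)+\alpha(\mu-\Delta)$. The dimensions of all the images thus add up to at least
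$$(D+1)(3v+\Delta)+D(v-\Delta)+\alpha(\mu-\Delta)\ge L_0v+\alpha\mu .$$
Dividing by $L_0m$ proves the lemma with $\gamma=\alpha/L_0$.
\end{proof}

A \emph{chain of length $j$} is a composition of $j$ maps from the lists of Lemma~\ref{lem:half}. It divides the length by $2^j$, and there are $L_0^j$ chains on a given space. Concatenating the outputs of several chains gives the two lemmas that we need. The first is a subspace design, in the sense of~\cite{GK}, with a constant number of subspaces.

\begin{lemma}\label{lem:side}
There are constants $T_1$ and $L_1$ such that, with $\delta\triangleq2^{-T_1}$, the following holds. For every power of two $h\ge2^{T_1}$ one can efficiently construct subspaces $Z_1,\ldots,Z_{L_1}\subseteq\F^{3h}$ of dimension $2h$ such that every subspace $V\subseteq\F^{3h}$ with $\dim V\le\delta h$ satisfies
$$\frac1{L_1}\sum_{\sigma=1}^{L_1}\dim(V\cap Z_\sigma)\le\frac{\dim V}{64}.$$
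\end{lemma}
\begin{proof}
Regard $\F^{3h}$ as a subspace of $\F^{4h}$. A chain of length $T_1+2$ maps $\F^{4h}$ to $\F^{\delta h}$. If $\dim V\le\delta h$, then every map of the chain receives a subspace of rate at most $1/2$. By Lemma~\ref{lem:half}, a random chain maps $V$ to a subspace whose mean dimension is at least $\beta\dim V$, where $\beta=((1+\gamma)/2)^{T_1+2}$.

Let $E:\F^{4h}\to\F^h$ be the concatenation of $2^{T_1}$ independent random chains. Apply the preceding bound to each chain in turn, with $V$ replaced by its intersection with the kernels of the earlier chains. The mean of $\dim(V\cap\ker E)$ is then at most
$$(1-\beta)^{2^{T_1}}\dim V\le\exp\bigl(-(1+\gamma)^{T_1+2}/4\bigr)\dim V .$$
Choose $T_1$ so that this is at most $\dim V/64$. For each of the $L_1=L_0^{(T_1+2)2^{T_1}}$ maps $E$, choose a $2h$-dimensional subspace of $\F^{3h}\cap\ker E$.
\end{proof}

\begin{lemma}\label{lem:centre}
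Let $\eta\triangleq2^{-19}\delta$. There are constants $T_2$ and $L_2$ such that for every power of two $h\ge2^{T_2}$ one can efficiently construct invertible $2h\times2h$ matrices $M_1,\ldots,M_{L_2}$ with the following property. For every subspace $V\subseteq\F^{2h}$ there is a $\tau$ such that the projection of $M_\tau V$ on the first $h$ coordinates has dimension at least $\min\{\dim V,h\}-2\eta h$.
\end{lemma}
\begin{proof}
The function $f$ is increasing, and its iterates at $\eta$ tend to one. Choose $T_2$ so that $T_2+1$ iterations take $\eta$ to at least $1-\eta$. Taking the best map at each step, we see that any subspace of $\F^{2h}$ of rate at least $\eta$ is mapped by some chain of length $T_2+1$ to a subspace of dimension at least $(1-\eta)h/2^{T_2}$.

Consider all concatenations $E:\F^{2h}\to\F^h$ of $2^{T_2}$ such chains; their number is a constant $L_2$. Given $V$, choose the chains in turn, each being the best one for the intersection of $V$ with the kernels of the earlier chains. If this intersection ever has rate below $\eta$, then $\dim EV\ge\dim V-2\eta h$. Otherwise each chain adds at least $(1-\eta)h/2^{T_2}$ to the dimension of the image, and $\dim EV\ge(1-\eta)h$. Finally, for each $E$ take an invertible matrix whose first $h$ rows span a space containing the rows of $E$.
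\end{proof}

\section{An Efficient Construction of Rank-Preserving Lists}
\label{sec:main}

The lists of Section~\ref{sec:const} make errors of constant relative size. One could try to halve the remaining kernel $\log n$ times, compressing it accurately each time. Each compression would need a list of polynomial size, for a total of $n^{O(\log n)}$. Instead, we use only invertible maps. Rank that an operation fails to move is then left nearby, and later operations collect it. This principle comes from the sorting network of Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} and from selection networks~\cite{Pip}. It is also related to the buffers of Capalbo et al.~\cite{CRVW}.

\subsection{The Defect of a Subspace}

Let $b_0=\max\{T_1,T_2\}$ and $N=2^\ell$, where $\ell\ge b_0$. Index the coordinates of $\F^{2N}$ by $-N+1,\ldots,N$, and let $W\subseteq\F^{2N}$ have dimension $N$. For $-N\le c\le N$, let $r(c)$ be the dimension of the projection of $W$ on the coordinates $i\le c$. The \emph{defect} at $c$ is
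$$d(c)\triangleq N+\min\{c,0\}-r(c).$$
Since $r$ increases in steps of zero or one,
\begin{equation}\label{eq:mono}
d(\pm N)=0,\qquad 0\le d(c)\le d(0)\le d(c)+|c| .
\end{equation}
Our goal is $d(0)=0$, which says that the first $N$ coordinates are an information set of $W$.

For an interval of coordinates $(a,a']$, let
$$V(a,a']\triangleq\{x|_{(a,a']}: x\in W,\ x_i=0\text{ for all }i\le a\}.$$
For $a\le c\le a'$, the projection of $V(a,a']$ on $(a,c]$ has dimension $r(c)-r(a)$. Suppose that we transform $W$ by applying an invertible matrix $G$ to the coordinates in $(a,a']$. Then $V(a,a']$ is replaced by $GV(a,a']$. The values $r(c)$ for $c\le a$ and for $c\ge a'$ do not change, and neither does the space $V$ of any interval disjoint from $(a,a']$. Operations on disjoint intervals can therefore be analysed separately.

We use three operations, where $h\ge 2^{b_0}$ is a power of two, $\sigma\in[L_1]$ and $\tau\in[L_2]$.
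\begin{itemize}
\item $\mathsf R(h,\sigma)$, for $4h\le N$, applies to $(h,4h]$ an invertible matrix whose first $h$ rows have kernel $Z_\sigma$.
\item $\mathsf L(h,\sigma)$, for $4h\le N$, applies to $(-4h,-h]$ an invertible matrix whose first $2h$ rows span $Z_\sigma$.
\item $\mathsf C(h,\tau)$, for $h\le N$, applies $M_\tau$ to $(-h,h]$.
\end{itemize}
A prime on $d$, and later on $\Phi$, denotes the value after an operation.

\begin{lemma}\label{lem:ops}
\begin{enumerate}[(i)]
\item If $d(h)\le\delta h$, then under $\mathsf R(h,\sigma)$ the mean of $d'(2h)$ over $\sigma$ is at most $d(4h)+d(h)/64$.
\item If $d(-h)\le\delta h$, then under $\mathsf L(h,\sigma)$ the mean of $d'(-2h)$ is at most $d(-4h)+d(-h)/64$.
\item For some $\tau$, the operation $\mathsf C(h,\tau)$ gives $d'(0)\le\max\{d(-h),d(h)\}+2\eta h$.
\end{enumerate}
\end{lemma}
\begin{proof}
In each case let $V$ be the space of the interval concerned, before the operation.
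\begin{enumerate}[(i)]
\item We have $\dim V=d(h)-d(4h)\le\delta h$. The first $h$ rows have rank $\dim V-\dim(V\cap Z_\sigma)$ on $V$. Hence $d'(2h)=d(4h)+\dim(V\cap Z_\sigma)$, and Lemma~\ref{lem:side} applies to $V$.
\item We have $\dim V^\perp=3h-r(-h)+r(-4h)=d(-h)-d(-4h)\le\delta h$. The first $2h$ rows have rank $2h-\dim(V^\perp\cap Z_\sigma)$ on $V$. Hence $d'(-2h)=d(-4h)+\dim(V^\perp\cap Z_\sigma)$, and Lemma~\ref{lem:side} applies to $V^\perp$.
\item We have $\dim V=h+d(-h)-d(h)$. By Lemma~\ref{lem:centre}, some $\tau$ gives
$$d'(0)\le d(-h)+h-\min\{\dim V,h\}+2\eta h=\max\{d(-h),d(h)\}+2\eta h.\qedhere$$
\end{enumerate}
\end{proof}

\subsection{The Network}

The \emph{sweep} $\mathsf S(b,\sigma)$ applies $\mathsf R(2^a,\sigma)$ and $\mathsf L(2^a,\sigma)$ for all $a\in\{b,b+2,b+4,\ldots\}$ with $a+2\le\ell$. The intervals involved are pairwise disjoint. They all use the same index $\sigma$, and this is what keeps the list small.

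\begin{construction}\label{con:net}
List the $2N\times2N$ matrices of all the transformations of the following form.
\begin{itemize}
\item For $b=\ell,\ell-1,\ldots,b_0+1$, perform \emph{round $b$}: choose $\sigma_1,\sigma_2,\sigma_3\in[L_1]$ and $\tau\in[L_2]$, and apply in this order
$$\mathsf S(b,\sigma_1),\quad\mathsf S(b+1,\sigma_2),\quad\mathsf S(b+2,\sigma_3),\quad\mathsf C(2^{\min\{b+3,\ell\}},\tau).$$
\item Then, at most $2^{b_0+1}$ times, exchange a coordinate $i\le0$ with a coordinate $j>0$.
\end{itemize}
\end{construction}

\begin{proposition}\label{prop:net}
For every $N$-dimensional subspace $W\subseteq\F^{2N}$, some transformation of Construction~\ref{con:net} takes $W$ to a subspace with $d(0)=0$.
\end{proposition}
\begin{proof}
Put $D_a=d(2^a)+d(-2^a)$ for $a<\ell$ and $D_a=0$ for $a\ge\ell$. Define
$$\Phi_b\triangleq\sum_{j\ge0}64^jD_{b+2j}.$$
We show that the choices can be made so that $\Phi_b\le\delta2^b$ at the start of round $b$. This holds for $b=\ell$, since $\Phi_\ell=0$. The proof has four steps.
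\begin{enumerate}
\item \emph{One sweep.} Suppose that $b\ge b_0$ and $\Phi_b\le\delta2^b$, and apply $\mathsf S(b,\sigma)$. For $a=b+2j$ we have $D_a\le\Phi_b\le\delta2^a$. If $a+2\le\ell$, then by Lemma~\ref{lem:ops}(i) and (ii) the mean of the new value of $D_{a+1}$ is at most $D_{a+2}+D_a/64$. If $a+2>\ell$, the same bound holds because $D_{a+1}=0$. Thus the mean of $\Phi'_{b+1}$ is at most
$$\sum_{j\ge0}64^j\Bigl(D_{b+2j+2}+\frac{D_{b+2j}}{64}\Bigr)\le\frac{\Phi_b}{64}+\frac{\Phi_b}{64}.$$
So some $\sigma$ gives $\Phi'_{b+1}\le\Phi_b/32$. In particular $\Phi'_{b+1}\le\delta2^{b+1}$, and the argument can be repeated for the next sweep.

\item \emph{The central operation.} After the three sweeps of round $b$ we have $\Phi_{b+3}\le2^{-15}\delta2^b$. Let $h=2^{\min\{b+3,\ell\}}$. Then $d(\pm h)\le\Phi_{b+3}$, and the operation $\mathsf C(h,\tau)$ does not change $\Phi_{b+3}$. By Lemma~\ref{lem:ops}(iii), for a suitable $\tau$ the round ends with
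$$d(0)\le\Phi_{b+3}+16\eta2^b\le2^{-14}\delta2^b .$$

\item \emph{The next round.} By (\ref{eq:mono}), both $D_{b-1}$ and $D_{b+1}$ are at most $2d(0)$. Hence, at the end of round $b$,
$$\Phi_{b-1}=D_{b-1}+64D_{b+1}+2^{12}\Phi_{b+3}\le\bigl(130\cdot2^{-14}+2^{-3}\bigr)\delta2^b\le\delta2^{b-1}.$$

\item \emph{The exchanges.} After all the rounds $\Phi_{b_0}\le\delta2^{b_0}$, so (\ref{eq:mono}) gives $d(0)\le2^{b_0+1}$. Regard the coordinates as linear forms on the current subspace. Together they span a space of dimension $N$. If $d(0)>0$, then one of the first $N$ forms is a combination of the other $N-1$, and some later form lies outside their span. Exchanging these two lowers $d(0)$ by one.\qedhere
\end{enumerate}
\end{proof}

\begin{theorem}\label{thm:main}
There is an absolute integer constant $C$ such that, for every prime power $q$ and all $1\le k\le n$, an $(n,k)_q$-rank-preserving list of size at most $n^C$ can be constructed efficiently.
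\end{theorem}
\begin{proof}
Let $N=2^\ell$ be the least power of two with $N\ge\max\{n,2^{b_0}\}$. Construction~\ref{con:net} lists at most
$$(L_1^3L_2)^\ell(N^2+1)^{2^{b_0+1}}=n^{O(1)}$$
matrices, and each is computed efficiently. Write the first $N$ rows of such a matrix as $(G_1\,|\,G_2\,|\,G_3)$, where the blocks have $n$, $N-k$ and $N+k-n$ columns. If $G_2$ has rank $N-k$, compute a $k\times N$ matrix $P$ whose kernel is the column space of $G_2$, and put $PG_1$ in the list.

Let $W\subseteq\F^n$ have dimension $k$. Then $W\times\F^{N-k}\times\{0\}\subseteq\F^{2N}$ has dimension $N$. By Proposition~\ref{prop:net}, some $(G_1\,|\,G_2\,|\,G_3)$ is injective on it. For this matrix, $G_2$ has rank $N-k$, and $G_1x$ lies outside the column space of $G_2$ for every nonzero $x\in W$. Thus $PG_1$ is injective on $W$.
\end{proof}

For coordinate subspaces, the dependence on $n$ can be reduced by hashing.

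\begin{corollary}\label{cor:cols}
For all $1\le k\le n$ one can efficiently construct a list $\cH(n,k)$ of $(2k)^{O(1)}\log n$ matrices of size $k\times n$ over $\F_q$ such that any $k$ columns are linearly independent in at least one of them.
\end{corollary}
\begin{proof}
Let $m$ be the least power of two with $m\ge4k^2$, and apply Proposition~\ref{prop:NN}(ii) with $\varepsilon=1/m$. On a given $k$-set the mean number of colliding pairs is at most $\binom k2\cdot2/m<1$, so some $g$ is injective on it. For every $g$ and every $H$ in an $(m,k)_q$-rank-preserving list, take the matrix whose $i$th column is column $g(i)$ of $H$, the columns of $H$ being numbered from zero.
\end{proof}

\section{Encoding and Decoding Schemes}
\label{sec:enc}

In this section $q=2$ and $\nu=\lceil\log n\rceil$. Positions outside the set $S$ of hot wires or stuck cells are called \emph{free}.

\subsection{Writing a Short Tag}

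The encoder must tell the decoder which matrix it used, and it may spend only $O(\log n)$ free positions on this. We use the weight modulo an integer, as in~\cite{KZ}, to select a linear map. Reading a seed from the word itself is the approach of~\cite{GS}.

\begin{lemma}\label{lem:tag}
For every integer $c\ge1$ there is an integer $c'\ge c$ such that, for $n\ge c'\nu$, there is an efficient map $\Psi:\F_2^n\to\F_2^{c\nu}$ with the following property. Given a word $x$, a set $F$ of $c'\nu$ positions and a target $y$, one can efficiently modify $x$ on $F$ so that $\Psi(x)=y$.
\end{lemma}
\begin{proof}
By Corollary~\ref{cor:cols}, there is a constant $p$ with $|\cH(n,c\nu)|\le\nu^p$. We may assume that $m=p+2$ is a power of two. Let $g_0,\ldots,g_{R-1}$ be the functions of Proposition~\ref{prop:NN}(ii) for this $m$ and $\varepsilon=1/(8m^3)$, so that $R=O(\nu)$. We view them as colourings of $[n]$. Choose $c'\ge8m^3$ so that $c'\nu/(2m)\ge\max\{R,c\nu\}$.

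To compute $\Psi(x)$, reduce the weight of $x$ modulo $R$ to obtain an index $j$. For $a=1,\ldots,p$, reduce modulo $\nu$ the weight of $x$ on the positions of colour $a$ under $g_j$. These $p$ digits, read as an integer modulo the size of the list, select a matrix $H\in\cH(n,c\nu)$. Output $Hx'$, where $x'$ agrees with $x$ on the positions of colour $p+1$ and is zero elsewhere.

Now let $F$ be given. Expanding the square shows that the mean over $j$ of
$$\sum_{a=0}^{m-1}\bigl(|F\cap g_j^{-1}(a)|-|F|/m\bigr)^2$$
is at most $m(|F|+\varepsilon|F|^2)\le(|F|/2m)^2$. Hence for some $j$ every colour occurs at least $|F|/(2m)\ge\max\{R,c\nu\}$ times in $F$. Choose $H$ in which $c\nu$ positions of $F$ of colour $p+1$ have independent columns, and set these positions so that $Hx'=y$. Next set the positions of $F$ of colours $1,\ldots,p$ so that the digits select $H$. Finally set those of colour $0$ so that the total weight is $j$ modulo $R$.
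\end{proof}

\subsection{Masking Codes and LPC Codes}

For $1\le k\le n$, let $H_1,H_2,\ldots$ be the list $\cH(n,k)$, and let $\beta_1,\beta_2,\ldots$ be the vectors of Proposition~\ref{prop:NN}(i) with $\varepsilon=1/(2k)$. Both lists have size $n^{O(1)}$. Fix $c$ so that, for every $k$, a position together with an index into each list fits in $c\nu$ bits. Let $c'$ and $\Psi$ be as in Lemma~\ref{lem:tag}. We write $x^{>\pi}$ for the word obtained from $x$ by setting positions $1,\ldots,\pi$ to zero.

\begin{construction}\label{con:code}
Let $k=n-t-2c'\nu-2\ge1$. The decoder reads $(\pi,i,j)=\Psi(x)$ and outputs $H_ix^{>\pi}+\beta_j$. The codeset of $v\in\F_2^k$ consists of the words that are decoded to $v$. Given $S$, $z$ and $v$, the encoder proceeds as follows.
\begin{itemize}
\item Let $F$ be the first $c'\nu$ free positions, let $\pi=\max F$, and let $K$ be the next $k$ free positions. Set $x|_S=z$, and set all other positions to zero.
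\item Find $i$ such that the columns of $H_i$ in $K$ are independent.
\item For each $j$, solve $H_ix^{>\pi}=v+\beta_j$ for $x|_K$. Keep an index $j$ whose solution has least weight, together with that solution.
\item Modify $x$ on $F$ so that $\Psi(x)=(\pi,i,j)$.
\end{itemize}
\end{construction}

\begin{theorem}\label{thm:lpc}
For all $0\le t<n$ there is an efficient $(n,t)$-masking code with overhead $O(\log n)$. For all $\lfloor(n-t)/2\rfloor\le w\le n-t$ there is an efficient $(n,t,w)$-LPC code with overhead $O(\log n)$.
\end{theorem}
\begin{proof}
If $n-t\le2c'\nu+2$, a single codeset suffices. Otherwise use Construction~\ref{con:code}. Its last step does not change $x^{>\pi}$ or $x|_S$. So the output agrees with $z$ on $S$ and is decoded to $v$, and the overhead is $2c'\nu+2$.

Now let $z=0$. Each coordinate of $x|_K$ is a nonzero linear form in $v+\beta_j$. The mean weight of $x|_K$ over $j$ is therefore at most $k(\frac12+\frac1{2k})$. Hence the output has weight at most
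$$c'\nu+\frac{k+1}2=\frac{n-t-1}2\le w .$$
Deleting the words of weight above $w$ from the codesets leaves an LPC code.
\end{proof}

For small $t$ the overhead can be lowered to the order of (\ref{eq:KT}).

\begin{theorem}\label{thm:mask}
For all $1\le t<n$ there is an efficient $(n,t)$-masking code with overhead $O(\log(t+1)+\log\log n)$.
\end{theorem}
\begin{proof}
Let $L=\lceil\log((t+1)|\cH(n,t)|)\rceil=O(\log(t+1)+\log\log n)$. If $n<(t+1)L$, then $\log n=O(\log(t+1)+\log\log n)$ and Theorem~\ref{thm:lpc} suffices.

Otherwise fix disjoint intervals $I_0,\ldots,I_t$ of length $L$. The decoder adds the $t+1$ words $x|_{I_j}$, and reads the sum as an index $j$ together with a matrix $H\in\cH(n,t)$. Let $\mathcal B$ be the code of length $n-L$ generated by $H$ with the columns in $I_j$ deleted. The decoder outputs the syndrome of $x|_{[n]\setminus I_j}$ under the parity-check matrix of $\mathcal B$ in reduced echelon form.

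The encoder chooses $j$ with $I_j\cap S=\varnothing$, and $H$ whose columns in $S$ are independent. Then $\mathcal B$ has dimension $t$, and $S$ is an information set of it. So each of the $2^{n-L-t}$ cosets of $\mathcal B$ has a word that equals $z$ on $S$. The encoder writes the word of the required coset outside $I_j$, and then sets $x|_{I_j}$ so that the sum names $j$ and $H$. The overhead is $L$.
\end{proof}

\section{Error-Correcting Masking Codes}
\label{sec:ecc}

Since Theorem~\ref{thm:main} applies to all subspaces, the codesets can be placed inside an error-correcting code, as in the partitioned codes of Heegard~\cite{Hee}.

\begin{theorem}\label{thm:ecc}
Let $P$ be a parity-check matrix, with $n-K$ rows, of a binary $[n,K]$ code $\cC$. Let $Q$ be a binary $L\times n$ matrix with $2^L\ge n^C$, and let $k=K-L-t\ge1$. Suppose that every nontrivial combination of the rows of $P$ and $Q$ has weight greater than $t$. Then there is an $(n,t)$-masking code of size $2^k$ whose codesets lie in $\cC$, and it is efficient given $P$ and $Q$.
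\end{theorem}
\begin{proof}
Index an $(n,k)_2$-rank-preserving list by vectors $\sigma\in\F_2^L$, with repetitions. A word $x\in\cC$ is decoded to $H_{Qx}\,x$. By the hypothesis, the $n-K+L+t$ equations
$$Px=0,\qquad Qx=\sigma,\qquad x|_S=z$$
are linearly independent. Their solutions form a coset of a $k$-dimensional subspace $W$ that does not depend on $\sigma$. The encoder finds $\sigma$ with $H_\sigma W=\F_2^k$, and solves these equations together with $H_\sigma x=v$.
\end{proof}

\begin{corollary}
Let $n=2^\mu-1$, $e\ge1$ and $0\le t\le n/2-(e+C)\sqrt{n+1}$. There is an efficient $(n,t)$-masking code that corrects $e$ errors and has overhead at most $(e+C)\mu$.
\end{corollary}
\begin{proof}
Let $\xi$ be primitive in $\F_{2^\mu}$. Let $P$ and $Q$ be the binary BCH checks for the first $e$ and the next $C$ odd powers of $\xi$. By the Carlitz--Uchiyama bound~\cite[Ch.~9]{MS}, every nontrivial combination of these rows has weight at least $2^{\mu-1}-(e+C-1)2^{\mu/2}>t$. Apply Theorem~\ref{thm:ecc}, and run a BCH decoder before the decoder given there. If $n-t\le(e+C)\mu$, a single codeset suffices.
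\end{proof}

The words written for fixed $S$ and $z$ form an $e$-error-correcting code of length $n-t$. So the overhead of any such code is at least $\log\binom{n-t}e$, and the corollary is optimal to within $O(\log n+e\log e)$ bits.

\section{Universal Sets}
\label{sec:univ}

A subset of $\F_q^n$ is \emph{$(n,k)$-universal} if its projection on any $k$ coordinates is all of $\F_q^k$. Equivalently, it is a covering array of strength $k$. Every codeset of an $(n,k)$-masking code is such a set.

For $q=2$ and $2\le k\le n/2$, the least size of a universal set lies between $\Omega(2^k\log n)$ and $O(k2^k\log n)$~\cite{KS}. Naor, Schulman and Srinivasan~\cite{NSS} constructed universal sets of size $2^kk^{O(\log k)}\log n$. Their construction is a standard tool for derandomizing parameterized algorithms, and we know of no earlier one whose size is within a polynomial in $k$ of the optimum.

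\begin{theorem}\label{thm:univ}
Let $q$ be a prime power and $2\le k\le n$.
\begin{enumerate}[(i)]
\item There is an $(n,k)$-universal set in $\F_q^n$ of size at most $q^kk^{O(1)}\log n$.
\item There is a set of at most $q^kn^C$ points that meets every affine subspace of $\F_q^n$ of codimension $k$.
\end{enumerate}
Each set is given as a list in which any entry is computed efficiently from its index.
\end{theorem}
\begin{proof}
\begin{enumerate}[(i)]
\item List the vectors $H^Tu$ for $H\in\cH(n,k)$ and $u\in\F_q^k$. If $k$ columns of $H$ are independent, then its row space takes every value on those coordinates.
\item List the vectors $H^Tu$ for $H$ in the list of Theorem~\ref{thm:main} and $u\in\F_q^k$. Write the affine subspace as $\{y:B^Ty=z\}$, where $B$ is an $n\times k$ matrix of rank $k$. Some $H$ is injective on the column space of $B$. Then $HB$ is invertible, and $B^TH^Tu=z$ has a solution.\qedhere
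\end{enumerate}
\end{proof}

The set in (ii) must meet $q^k$ parallel subspaces, so its size is optimal up to the factor $n^C$. By (i), an algorithm that needs a random two-colouring of $n$ elements to take prescribed values on $k$ unknown elements can be made deterministic by trying $2^kk^{O(1)}\log n$ colourings.

\end{document}
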